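\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hessian equations with measurable right-hand side]
{Pogorelov interior estimates for Hessian equations with measurable right-hand side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $C^{1,\alpha}$ theorem of Caffarelli and the $W^{2,1+\ve}$ theorem of De Philippis--Figalli--Savin and Schmidt from the Monge--Amp\`ere equation to every $k$-Hessian equation. If $0<\la\leqslant\s_k(D^2u)\leqslant\Lambda$ in the weak sense and $u$ vanishes on the boundary, or more generally admits a $k$-convex barrier, then $u$ is locally in $C^{1,\alpha}\cap W^{2,p}$ for all $\alpha<\la/\Lambda$ and $p<\Lambda/(\Lambda-\la)$. The right-hand side is only measurable, no convexity beyond $k$-convexity is assumed, and the exponents depend neither on $k$ nor on the dimension. The main step is a Pogorelov estimate for second differences in which the equation is never differentiated. The same estimates follow for sum-of-Hessians equations.
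\end{abstract}

\maketitle

\section{Introduction}

The interior regularity theory of the Monge--Amp\`ere equation $\det D^2u=f$ has two parts. When $f$ is smooth and positive, Pogorelov's estimate \cite{Po} bounds the Hessian of a solution with affine boundary values. When $f$ is only known to lie between two positive constants, Caffarelli \cite{C91} proved that such a solution is $C^{1,\alpha}$. It also belongs to $W^{2,1}$ by De Philippis--Figalli \cite{DF}, and to $W^{2,1+\ve}$ by De Philippis--Figalli--Savin \cite{DFS} and Schmidt \cite{Sch}. If $f$ is moreover continuous, it belongs to every $W^{2,p}$ \cite{C90}.

For the $k$-Hessian equation
\begin{equation}\label{eq}
\s_k(D^2u)=f\quad\text{in }\Omega\subset\R^n,\qquad 2\leqslant k\leqslant n,
\end{equation}
the first part of this theory is due to Chou and Wang \cite{CW}. They bound $D^2u$ in a region where $u$ lies below a $k$-convex function $w$ with the same boundary values. Li--Ren--Wang \cite{LRW} treated right-hand sides depending on the gradient, for $(k+1)$-convex solutions. Dong--Xu--Zhang \cite{DXZ} proved Pogorelov estimates for sums of Hessian operators, by viewing such a sum as a single Hessian operator in more variables. Each of these proofs differentiates the equation twice.

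The second part is harder to extend. Its proofs normalize convex sections by affine maps, whereas for $k<n$ the solutions are not convex and the equation is not affine invariant. The case $k=2$ was settled recently. After the Hessian estimate of Li--Wu \cite{LW} and the Schauder estimate of Chen--Zhou--Zhu \cite{CZZ}, He \cite{He} proved the $C^{1,\alpha}$ estimate and Lyu \cite{Ly1} gave $C^{1,\alpha}$ and $W^{2,1+\ve}$ estimates for $f$ between positive constants. For $3\leqslant k\leqslant n-1$ and such $f$, solutions are known to be locally Lipschitz (see \cite{He,LMZ}) and, by Lyu \cite{Ly2}, to lie in $W^{2,1}_{\rm loc}$. Lyu also proved $W^{2,p}$ estimates for continuous $f$, in the interior under an a priori regularity assumption \cite{Ly2} and globally for the Dirichlet problem \cite{Ly3}; see also \cite{JLZ} for related work. To our knowledge, for measurable $f$ and $3\leqslant k\leqslant n-1$, neither the $C^{1,\alpha}$ theorem nor the $W^{2,1+\ve}$ theorem was known, even in a ball with zero boundary values.

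In this paper we prove both theorems for all $k$ and $n$, with explicit exponents.

We first fix some notation. For a symmetric matrix $X$, let $\s_k(X)$ be the $k$-th elementary symmetric function of its eigenvalues, and let
\[
\Gamma_k=\{X \mid \s_j(X)>0,\ j=1,\dots,k\}.
\]
A continuous function $u$ on a bounded domain $\Omega$ is \emph{$k$-convex} if $D^2u\in\overline\Gamma_k$ in the viscosity sense. It is a \emph{weak solution} of \eqref{eq} if, in addition, its Hessian measure $\mu_k[u]$ in the sense of Trudinger--Wang \cite{TW1,TW2} equals $f\,dx$. Throughout, $f$ is measurable and there are constants $0<\la<\Lambda$, $\theta\in(0,1)$ and $r_0>0$ such that
\begin{equation}\label{pinch}
\la\leqslant f\leqslant\Lambda,\qquad
\operatorname*{ess\,inf}_{B_{r_0}(x)\cap\Omega}f\ \geqslant\ \theta\operatorname*{ess\,sup}_{B_{r_0}(x)\cap\Omega}f\quad\text{for all }x\in\Omega.
\end{equation}
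The second condition is no restriction, since it always holds with $\theta=\la/\Lambda$. If $f$ is uniformly continuous, then every $\theta<1$ is allowed. We call a constant \emph{structural} if it depends only on $n$, $k$, $\la$, $\Lambda$, $\theta$, $r_0$ and the exponents $\alpha$, $p$ below.

\begin{theorem}\label{thm1}
Let $u$ be a weak solution of \eqref{eq} with \eqref{pinch}. Let $w$ be a $k$-convex function in $\Omega$ such that $G=\{u<w\}\Subset\Omega$. Then $u\in C^{1,\alpha}_{\rm loc}(G)$ for every $0<\alpha<\theta$.

If $u$ is bounded and $w$ is Lipschitz, then
\begin{equation}\label{pog}
(w-u)^{1+\alpha}(x)\,\big(u(x+h)+u(x-h)-2u(x)\big)\leqslant C|h|^{1+\alpha}
\end{equation}
for $x\in G$ and $|h|\leqslant r:=\frac14\min\{r_0,\operatorname{dist}(G,\partial\Omega)\}$. Here $C$ depends only on structural constants, $r$, $\|u\|_{L^\infty}$ and $\|w\|_{C^{0,1}}$.
\end{theorem}

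The barrier $w$ is the one used by Chou and Wang. Our second theorem passes from any H\"older bound on the gradient to higher integrability of the Hessian, and it needs no barrier.

\begin{theorem}\label{thm2}
Let $u$ be a weak solution of \eqref{eq} with \eqref{pinch}. If $u\in C^{1,\alpha}(\Omega)$ for some $\alpha\in(0,1)$, then
\[
\|u\|_{W^{2,p}(\Omega')}\leqslant C\qquad\text{for }\ \Omega'\Subset\Omega,\quad 1<p<\min\Big\{\frac1{1-\theta},\frac{1+\alpha}{1-\alpha}\Big\}.
\]
Here $C$ depends only on structural constants, $\Omega'$, $\Omega$ and $\|u\|_{C^{1,\alpha}}$. In particular, in Theorem \ref{thm1} we have $u\in W^{2,p}_{\rm loc}(G)$ for every $p<1/(1-\theta)$.
\end{theorem}

For the Dirichlet problem a barrier is available, and we obtain the following.

\begin{corollary}\label{cor1}
Let $u\in C(\overline\Omega)$ be a weak solution of \eqref{eq} with \eqref{pinch}. Assume that either
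\begin{enumerate}
\item[(A)] $u=0$ on $\partial\Omega$; or
\item[(B)] $\partial\Omega$ is smooth and uniformly $(k-1)$-convex, and $u|_{\partial\Omega}$ is smooth.
\end{enumerate}
Then for $\Omega'\Subset\Omega$, $0<\alpha<\theta$ and $1<p<1/(1-\theta)$,
\begin{equation}\label{est}
\|u\|_{C^{1,\alpha}(\Omega')}+\|u\|_{W^{2,p}(\Omega')}\leqslant C,
\end{equation}
where $C$ depends only on structural constants, $\Omega'$, $\Omega$ and $u|_{\partial\Omega}$. Thus \eqref{est} always holds for
\[
\alpha<\frac{\la}{\Lambda},\qquad p<\frac{\Lambda}{\Lambda-\la},
\]
and it holds for all $\alpha<1$ and $p<\infty$ if $f\in C(\overline\Omega)$.
\end{corollary}

The lifting of Dong--Xu--Zhang \cite{DXZ} carries these estimates over to the operators
\[
F(X)=\s_k(X)+\sum_{j=1}^m a_j\s_{k-j}(X),\qquad m<k.
\]
We assume that $a_j\geqslant0$ and that $t^m+\sum_j(-1)^ja_jt^{m-j}$ has only real roots $y_1,\dots,y_m$. This covers both sets of conditions in \cite{DXZ}. A $C^2$ function $u$ is \emph{admissible} if $D^2u\oplus\operatorname{diag}(y_1,\dots,y_m)\in\Gamma_k$.

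\begin{corollary}\label{cor2}
Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be admissible, with $u=0$ on $\partial\Omega$, and suppose that $f=F(D^2u)$ satisfies \eqref{pinch}. Then \eqref{est} holds for the same $\alpha$ and $p$. The constant depends only on structural constants, $a_1,\dots,a_m$, $\Omega'$, $\Omega$ and the modulus of continuity of $u$.
\end{corollary}

No semi-convexity condition is needed, for any $k$. Since only the size of $f$ is used, the right-hand side may depend on $u$ and $Du$ in any way that keeps it between $\la$ and $\Lambda$.

\begin{remark}
For $k\geqslant3$ the barrier cannot be dropped. Near the origin, Caffarelli's example \cite{C93}
\[
\rho+\rho^{k/2}(1+x_k^2),\qquad \rho=|(x_1,\dots,x_{k-1})|,
\]
is a weak solution with $f$ between positive constants, and it is not $C^1$. Mooney's examples \cite{Mo} belong to no $W^{2,1+\ve}$. For $k=2$ a barrier always exists; see Remark \ref{k2}.

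The exponents must degenerate as $\theta\to0$. Take one of Wang's planar examples \cite{W95}, add $\frac12(x_3^2+\dots+x_k^2)$, and regard the sum as a function on $\R^n$. For small $\ve$ and $c$, the function $\ve\big(1+\sum_{i\leqslant k}x_i^2-c\sum_{i>k}x_i^2\big)$ is a barrier on a long cylinder. We do not claim that our rate of degeneration is optimal.
\end{remark}

Both theorems come from comparing $u$, along a line, with a parabola of large second derivative $M$ that touches it from above at two points. For Theorem \ref{thm1} we maximize a weighted gap between the parabola and $u$ over all lines, all points and all $M$. Varying $M$ shows that the second derivatives at the two contact points average to at most $\alpha M$. At the point where the gap is measured, the second derivative is essentially at least $M$. This makes $\s_k$ larger there by almost the factor $1/\alpha$, which contradicts \eqref{pinch}. The main difficulty is the gradient of the weight $w-u$. In the classical argument it is absorbed by third derivatives of $u$, and Lemma \ref{key} is our substitute for that step. For Theorem \ref{thm2} we integrate the same gain over the set covered by all these parabolas.

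Several ingredients have older sources. A maximum principle for second differences appears in Caffarelli's contraction theorem \cite{C00}. Three-point functions and envelopes were used to prove convexity by Korevaar \cite{Ko} and Alvarez--Lasry--Lions \cite{ALL}. The idea of gaining from the variation along a chord is due to Ishii--Lions \cite{IL}. The decomposition in Section 5 is a second order version of the rising sun lemma of F.~Riesz.

The paper is organized as follows. Section 2 collects facts on $\s_k$ and on weak solutions. Section 3 contains the key inequality. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5, and the corollaries in Section 6.

\section{Preliminaries}

We identify symmetric matrices with quadratic forms and vectors with linear forms. Thus $X[\xi]=\xi^TX\xi$, while $\xi^2$ stands for $\xi\otimes\xi$ and $2\xi\zeta$ for $\xi\otimes\zeta+\zeta\otimes\xi$. Given a unit vector $e$, we write
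\[
X=(a,b,A)\quad\text{if}\quad X=ae^2+2eb+A,
\]
where $a\in\R$, $b\perp e$ and $Ae=0$. We abbreviate $(a,0,A)$ to $a\oplus A$. The symbols $\s_{l;i}$ and $\s_{l;ij}$ denote $\s_l$ with the indicated eigenvalues omitted, and $T(X)=D\s_k(X)$.

\begin{lemma}\label{sigmak}
Let $X=(a,b,A)\in\Gamma_k$.
\begin{itemize}
\item[(1)] $\Gamma_k$ is a convex cone and a component of $\{\s_k>0\}$, and $\s_k^{1/k}$ is concave on it. If $Y\in\overline\Gamma_k$, in particular if $Y\geqslant0$, then $X+Y\in\Gamma_k$ and $\s_k(X+Y)\geqslant\s_k(X)$.
\item[(2)] $T(X)>0$, $\operatorname{tr}T(X)=(n-k+1)\s_{k-1}(X)$, and $\s_k(X+s\xi^2)=\s_k(X)+sT(X)[\xi]$ for all $s\in\R$.
\item[(3)] $a\oplus A\in\Gamma_k$ and $A\in\Gamma_{k-1}$.
\item[(4)] If $q=\s_k(X)/\s_{k-1}(X)$, then $X-\frac qnI\in\overline\Gamma_k$. Hence $q\leqslant n\s_k(X)^{1/k}$.
\item[(5)] $\s_{k-1;ij}^2\leqslant k\,\s_{k-1;i}\,\s_{k-1;j}$ for $i\ne j$.
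\end{itemize}
\end{lemma}

\begin{proof}
For (1) and (2), see \cite{CNS,W09}. The matrix $a\oplus A$ is the average of $X$ and its reflection $(a,-b,A)$. Omitting an eigenvalue maps $\Gamma_k$ into $\Gamma_{k-1}$, so (3) follows. The roots $s_j$ of $s\mapsto\s_k(X-sI)$ are real and positive, and $\sum1/s_j=(n-k+1)/q$. This gives (4). Finally, by Newton's inequality,
\[
\s_{k-1;i}\s_{k-1;j}-\s_k\s_{k-2;ij}=\s_{k-1;ij}^2-\s_{k;ij}\s_{k-2;ij}\geqslant\tfrac1k\s_{k-1;ij}^2,
\]
which gives (5).
\end{proof}

The next lemma measures the ellipticity in a direction that need not be an eigenvector.

\begin{lemma}\label{ell}
If $X\in\Gamma_k$, $P\geqslant0$ and $|e|=1$, then
\[
\s_k(X+P)\geqslant\s_k(X)\Big(1+\frac{P[e]}{X[e]^++(n+2)\s_k(X)^{1/k}}\Big).
\]
\end{lemma}

\begin{proof}
Let $\kappa_1\geqslant\dots\geqslant\kappa_n$ be the eigenvalues of $X$, and put $\rho=\max\{-\kappa_n,0\}$ and $q=\s_k/\s_{k-1}$. We claim that for some $t\in[0,1]$ independent of $i$,
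\begin{equation}\label{ell1}
\s_k/\s_{k-1;i}\leqslant t\kappa_i+(n+2)\s_k^{1/k},\qquad i=1,\dots,n.
\end{equation}
We have
\[
\frac{\s_k}{\s_{k-1;i}}=q+\kappa_i\,\frac{\s_k\s_{k-2;i}}{\s_{k-1}\s_{k-1;i}},
\]
and the last quotient lies in $(0,1]$ because $\s_{k;i}\s_{k-2;i}\leqslant\s_{k-1;i}^2$. Thus $\s_k/\s_{k-1;i}\leqslant\kappa_i+\rho+q$. If $\rho^k\leqslant k\s_k$, this proves \eqref{ell1} with $t=1$.

Suppose that $\rho^k>k\s_k$, and let $i<n$. For $1\leqslant l\leqslant k-1$ we have $0<\s_{l;i}=\s_{l;in}-\rho\s_{l-1;in}$. Hence $\s_{k-2;in}\geqslant\rho^{k-2}$ and $z:=\s_{k-1;in}/\s_{k-2;in}>\rho$. Since $\s_{k-1;n}=(z+\kappa_i)\s_{k-2;in}$, Lemma \ref{sigmak} (5) gives
\[
\s_{k-1;i}\geqslant\frac{z^2\s_{k-2;in}}{k(z+\kappa_i^+)}\geqslant\frac{\rho^k}{k(\kappa_i+2\rho)}.
\]
The final bound also holds for $i=n$, since $\s_{k-1;n}\geqslant\rho^{k-1}$ by the same induction. Take $t=k\s_k/\rho^k<1$. Then $\s_k/\s_{k-1;i}\leqslant t\kappa_i+2t\rho$ and $t\rho\leqslant t^{1/k}\rho\leqslant2\s_k^{1/k}$. This proves \eqref{ell1}.

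By \eqref{ell1}, $\s_kT^{-1}[e]\leqslant X[e]^++(n+2)\s_k^{1/k}$, where $T=T(X)$. If $P[e]>0$, put $\xi=Pe/\sqrt{P[e]}$. The Cauchy--Schwarz inequality gives $P\geqslant\xi^2$ and $T[\xi]\geqslant P[e]/T^{-1}[e]$. We conclude by Lemma \ref{sigmak} (1), (2).
\end{proof}

We use the following facts from \cite{TW1,TW2}. Mollifications and continuous suprema of $k$-convex functions are $k$-convex. The measure $\mu_k[u]$ is local and is weakly continuous under locally uniform convergence. If $u,v\in C(\overline\Omega)$ are $k$-convex, $\mu_k[u]\geqslant\mu_k[v]$ and $u\leqslant v$ on $\partial\Omega$, then $u\leqslant v$. We write $u^\de$ for the standard mollification of $u$.

\begin{lemma}\label{weak}
Let $u$ be a weak solution of \eqref{eq} in a ball in which $0<\la_0\leqslant f\leqslant\Lambda_0$.
\begin{itemize}
\item[(1)] $D^2u^\de\in\Gamma_k$ and $\s_k(D^2u^\de)\geqslant\la_0$. Moreover $\s_k(D^2u^\de)\to f$ in $L^1_{\rm loc}$ as $\de\to0$.
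\item[(2)] If $\varphi\in C^2$ touches $u$ from below at $x$ and $D^2\varphi(x)\in\Gamma_k$, then $\s_k(D^2\varphi(x))\leqslant\Lambda_0$.
\end{itemize}
\end{lemma}

\begin{proof}
On a smaller ball, solve the Dirichlet problem with smoothed data \cite{CNS}. By \cite{Tr,TW1}, this exhibits $u$ as a uniform limit of smooth $u_j$ with $D^2u_j\in\Gamma_k$, $\la_0\leqslant\s_k(D^2u_j)\leqslant\Lambda_0$ and $\s_k(D^2u_j)\to f$ in $L^1$. Property (2) is stable under uniform limits.

Applying Jensen's inequality to $u_j^\de$ and letting $j\to\infty$, we get
\[
\s_k(D^2u^\de)\geqslant f_\de:=\big((f^{1/k})^\de\big)^k\geqslant\la_0 .
\]
Now $f_\de\to f$ in $L^1_{\rm loc}$. The nonnegative functions $\s_k(D^2u^\de)-f_\de$ therefore tend to zero as measures, and hence in $L^1_{\rm loc}$.
\end{proof}

\begin{lemma}\label{mass}
Let $v_0,v_1$ be $k$-convex in $B_2$ with $|v_0|,|v_1|\leqslant N$, and let $\chi\in C_c^\infty(B_1)$. Then
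\[
\Big|\int\chi\,d\mu_k[v_1]-\int\chi\,d\mu_k[v_0]\Big|\leqslant C(n,k,N,\chi)\sup_{B_1}|v_1-v_0|.
\]
\end{lemma}

\begin{proof}
By mollification we may assume that $v_t=(1-t)v_0+tv_1$ is smooth. Since $T(D^2v_t)$ is divergence free, the difference equals
\[
\int_0^1\!\!\int(v_1-v_0)\operatorname{tr}\big(T(D^2v_t)D^2\chi\big)\,dx\,dt.
\]
So it suffices to bound $\int_{B_1}\s_{k-1}(D^2v_t)$. The same integration by parts bounds the integral of $\s_l(D^2v_t)$ over a ball by $CN$ times the integral of $\s_{l-1}(D^2v_t)$ over a slightly larger ball. Induction on $l$ finishes the proof.
\end{proof}

The following gradient bound is a special case of the estimates in \cite{LMZ}. We include a short proof by the method of \cite{IL}.

\begin{lemma}\label{lip}
A bounded weak solution of \eqref{eq} in $B_3$ with $\la\leqslant f\leqslant\Lambda$ is Lipschitz in $B_1$, with a constant depending only on $n$, $k$, $\Lambda$ and $\operatorname{osc}u$.
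\end{lemma}

\begin{proof}
Fix $z\in B_1$. Let $v=u^\de-\sup_{B_2}|u^\de-u|$, $\omega(t)=t-t^2/8$, $N=4\operatorname{osc}u$ and $L\geqslant N$. Suppose that
\[
v(x)-u(y)-L\omega(|x-y|)-N|y-z|^2
\]
has a positive maximum over $x,y\in\overline B_1(z)$. At the maximum, $|y-z|<\frac12$ and $0<|x-y|<\frac12$. Put $e=(x-y)/|x-y|$ and $D^2v(x)=(a,b,A)$. Varying $x$ along $e$ gives $a\leqslant-L/4$. By Lemma \ref{sigmak} (3), $\s_k(A)/\s_{k-1}(A)>L/4$, and so $A-\frac L{4n}I\in\overline\Gamma_k$ by (4).

For $\xi=se+\xi'$ with $\xi'\perp e$, the function
\[
\varphi(y+\xi)=v(x+\xi')-L\omega(|x-y|-s)-N|y+\xi-z|^2
\]
touches $u$ from below at $y$, up to a constant. Since $D^2\varphi(y)\geqslant A-2NI$, this contradicts Lemma \ref{weak} (2) when $L$ is large. Hence $v(x)-u(z)\leqslant L|x-z|$, and we let $\de\to0$.
\end{proof}

\section{A Key Concavity Lemma}

In this section $e$ is a fixed unit vector. The determinant is invariant under shears along $e$, but $\s_k$ is not. The first two lemmas make up for this. One removes the off-diagonal block of a matrix, and the other inserts a small one.

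\begin{lemma}\label{remove}
Let $X=(a,b,A)\in\Gamma_k$ and $\nu>a$. Put
\[
A^*=A+\frac{b^2}{\nu-a}\in\Gamma_{k-1},\qquad q=\frac{\s_k(A^*)}{\s_{k-1}(A^*)}.
\]
Then $a+q>0$, and $B=A-b^2/(a+q)$ satisfies
\[
\nu\oplus B\in\Gamma_k,\qquad \s_k(\nu\oplus B)=\frac{\nu+q}{a+q}\,\s_k(X).
\]
\end{lemma}

\begin{proof}
The matrix
\[
Y=\nu\oplus A^*=X+(\nu-a)\Big(e-\frac b{\nu-a}\Big)^2
\]
lies in $\Gamma_k$. The matrix $T=T(Y)$ is block diagonal, $T[e]=\s_{k-1}(A^*)$, and $\s_k(Y)=(\nu+q)T[e]$. By Lemma \ref{sigmak} (2),
\[
0<\s_k(X)=(a+q)T[e]-\frac{T[b]}{\nu-a}.
\]
Hence $a+q>0$. Since
\[
\nu\oplus B=Y-\frac{\nu+q}{a+q}\cdot\frac{b^2}{\nu-a},
\]
the same lemma gives the stated value of $\s_k(\nu\oplus B)$. On the segment from $Y$ to $\nu\oplus B$ the function $\s_k$ is affine, hence positive. So this segment stays in $\Gamma_k$.
\end{proof}

\begin{lemma}\label{insert}
Let $W=\nu\oplus B\in\Gamma_k$ with $\nu>0$. Let $0<\ve\leqslant1$, $\omega\perp e$ and $k|\omega|^2\leqslant\ve^2$. Then
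\[
W_\omega=B+(1+\ve)\nu\,(e^2+\omega^2)+2\nu\,e\omega
\]
lies in $\Gamma_k$, and $\s_k(W_\omega)\geqslant\s_k(W)$.
\end{lemma}

\begin{proof}
Take $e=e_1$ and $B$ diagonal, and evaluate the symbols $\s_{l;i}$, $\s_{l;ij}$ at $W$. Expanding in principal minors, we find
\[
\frac{\s_k(W_\omega)-\s_k(W)}{\nu}
=\ve\s_{k-1;1}+\sum_{j>1}\omega_j^2\big((2\ve+\ve^2)\nu\s_{k-2;1j}+(1+\ve)\s_{k-1;1j}\big).
\]
Only $\s_{k-1;1j}$ can be negative. If it is, then $\s_{k-1;j}\leqslant\nu\s_{k-2;1j}$, and Lemma \ref{sigmak} (5) gives
\[
2|\s_{k-1;1j}|\leqslant\ve\nu\s_{k-2;1j}+\frac k\ve\s_{k-1;1}.
\]
Hence $\s_k(W_\omega)\geqslant\s_k(W)$. The same holds for $W_{s\omega}$, $0\leqslant s\leqslant1$, and $W_0\in\Gamma_k$. Therefore $W_\omega\in\Gamma_k$.
\end{proof}

We now prove the key inequality. In the application, $X_1$ and $X_2$ are the normalized Hessians at the two contact points, and $g$ comes from the gradient of the weight.

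\begin{lemma}\label{key}
Let $0<\alpha<\beta<1$ and $\gamma=\frac{1+\alpha}{1-\alpha}$. There is $c=c(n,k,\alpha,\beta)>0$ with the following property. Let $t_1,t_2>0$ with $t_1+t_2=1$, and put $\vartheta=t_2-t_1$. Let $X_i=(a_i,b_i,A_i)\in\Gamma_k$, $i=1,2$, satisfy
\begin{equation}\label{hyp}
d_i:=1-a_i>0,\qquad\frac{t_1}{d_1}+\frac{t_2}{d_2}\leqslant2(\gamma+1)t_1t_2.
\end{equation}
Then for every $g\in\R^n$ with $|g|\leqslant c$, the matrix
\begin{equation}\label{H}
H=\sum_{i=1}^2t_i\Big(A_i+\frac{(b_i+g)^2}{d_i}-g^2\Big)+(e+\vartheta g)^2+t_1t_2\,g^2
\end{equation}
lies in $\Gamma_k$, and
\[
\s_k(H)\geqslant\min\big\{\s_k(X_1)/\beta,\ \s_k(X_2)/\beta,\ c\big\}.
\]
\end{lemma}

\begin{proof}
Put $c_0=\frac1{4(\gamma+1)}$. From \eqref{hyp}, $t_1t_2\leqslant\frac14$ and the convexity of $1/d$ we get
\begin{equation}\label{k1}
t_2d_1\geqslant2c_0,\qquad t_1d_2\geqslant2c_0,\qquad t_1a_1+t_2a_2\leqslant1-\frac2{\gamma+1}=\alpha.
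\end{equation}
Fix $0<\ve\leqslant c_0/20$ with $\frac{1-2\ve}{\alpha+\ve}\geqslant\frac1\beta$, and let $\nu=1-3\ve$. Then $\nu-a_i=d_i-3\ve\geqslant d_i/2$. Let $A_i^*$, $q_i$, $B_i$ be given by Lemma \ref{remove} for $X_i$ and $\nu$. Since $a_i+q_i>0$,
\begin{equation}\label{k2}
q_i\leqslant\ve\quad\text{implies}\quad d_i<2.
\end{equation}

\textbf{Case 1:} $\max\{q_1,q_2\}>\ve$. We may assume that $q_2>\ve$ and $t_2\geqslant c_0$. Indeed, if both $q_i$ exceed $\ve$, we use the index with the larger $t_i$. If only $q_2$ does, then $t_2\geqslant c_0$ by \eqref{k1} and \eqref{k2}. Using $(b_2+g)^2\geqslant\frac12b_2^2-g^2$, we obtain
\[
A_2+\frac{(b_2+g)^2}{d_2}\geqslant\frac34A_2+\frac14A_2^*-\frac{g^2}{2c_0}.
\]
Therefore, for $|g|\leqslant1$,
\[
H\geqslant t_1(1\oplus A_1)+\frac{3t_2}4(1\oplus A_2)+\frac{t_2}4A_2^*-C(c_0)|g|I.
\]
By Lemma \ref{sigmak} (3) and (4), $1\oplus A_i\in\Gamma_k$ and $A_2^*-\frac\ve nI\in\overline\Gamma_k$. If $|g|$ is small, it follows that $H-\frac{c_0\ve}{8n}I\in\overline\Gamma_k$. Hence $H\in\Gamma_k$ and $\s_k(H)\geqslant(\frac{c_0\ve}{8n})^k$.

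\textbf{Case 2:} $q_1,q_2\leqslant\ve$. By \eqref{hyp} and \eqref{k2}, $t_1t_2\geqslant c_0$. Write $g=g_1e+\tau$ with $\tau\perp e$. Completing the square twice, we get
\begin{align*}
\frac{(b_i+g)^2}{d_i}-g^2&\geqslant2(b_i+g)\tau-d_i\tau^2-g^2\\
&=2b_i\tau+a_i\tau^2-g_1^2e^2
\geqslant-\frac{b_i^2}{a_i+q_i}-\ve\tau^2-g_1^2e^2.
\end{align*}
Also $g^2\geqslant\frac12\tau^2-g_1^2e^2$. With $B=t_1B_1+t_2B_2$ and $\rho=1+\vartheta g_1$, these inequalities give
\[
H\geqslant B+(\rho^2-2g_1^2)\,e^2+2\rho\vartheta\,e\tau+\Big(\vartheta^2+\frac{c_0}2-\ve\Big)\tau^2.
\]
Put $\omega=\rho\vartheta\tau/\nu$. If $|g|$ is small, then
\[
\rho^2-2g_1^2\geqslant(1+\ve)\nu,\qquad\frac{(1+\ve)\rho^2}\nu\leqslant1+6\ve,\qquad k|\omega|^2\leqslant\ve^2.
\]
Since $c_0/2-\ve\geqslant6\ve$, we conclude that $H\geqslant W_\omega$, where $W=\nu\oplus B\in\Gamma_k$. By Lemma \ref{insert}, $H\in\Gamma_k$. By the same lemma, the concavity of $\log\s_k$ and Lemma \ref{remove},
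\[
\s_k(H)\geqslant\prod_{i}\s_k(\nu\oplus B_i)^{t_i}
\geqslant\prod_i\Big(\frac{\nu+\ve}{a_i+\ve}\,\s_k(X_i)\Big)^{t_i}
\geqslant\frac{1-2\ve}{\alpha+\ve}\min_i\s_k(X_i).
\]
In the second step we used that $\frac{\nu+q}{a_i+q}$ decreases for $q>-a_i$. In the last step we used \eqref{k1} and the arithmetic-geometric mean inequality.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{proof}
We may replace $w$ by a mollification minus a small constant, so that the new barrier lies below $w$ near $\overline G$. It therefore suffices to treat bounded $u$ and smooth $w$. By Lemma \ref{lip} and scaling, $|Du|,|Dw|\leqslant L$ in the $3r$-neighborhood of $G$, for a controlled constant $L\geqslant1$. Fix $\beta\in(\alpha,\theta)$ and $0<\de<r$, and put
\[
\gamma=\frac{1+\alpha}{1-\alpha},\qquad\eta=w-u,\qquad v=u^\de-2L\de.
\]
In the $2r$-neighborhood of $G$ we have $v\leqslant u-L\de$ and $|Dv|\leqslant L$.

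\textbf{Step 1. The test function.} For $0<\ell_1,\ell_2\leqslant r$ write
\begin{equation}\label{t}
\ell=\ell_1+\ell_2,\qquad t_1=\ell_2/\ell,\qquad t_2=\ell_1/\ell.
\end{equation}
For $x\in G$, $e\in\mathbb S^{n-1}$ and $M>0$, consider
\[
P=\eta(x)^{2\gamma}M^\gamma\psi,\qquad
\psi=t_1v(x-\ell_1e)+t_2v(x+\ell_2e)-\frac M2\ell_1\ell_2-u(x).
\]
We shall bound $P$ from above independently of $\de$. The Lipschitz bound gives
\[
\psi+\frac M2\ell_1\ell_2+L\de\leqslant\frac{2L\ell_1\ell_2}\ell.
\]
Hence, wherever $\psi>0$,
\begin{equation}\label{size}
\ell_1,\ell_2\geqslant\frac\de2,\qquad\ell\leqslant\frac{4L}M,\qquad P\leqslant2L^2\eta^{\gamma+1}(\eta M)^{\gamma-1}.
\end{equation}
Since $\eta=0$ on $\partial G$, a positive supremum of $P$ is attained. From now on $x_0$, $e$, $\ell_i$, $t_i$, $M$ and $\psi$ denote the values at a maximum point, and $\eta_0=\eta(x_0)$. By \eqref{size} it suffices to bound $\eta_0M$. Suppose that $\eta_0M$ is large. Then $M$ is large and $\ell<r$, so the maximum is interior in all variables.

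\textbf{Step 2. The contact points.} Choose coordinates $x=(s,x')$ with $x_0=0$ and $e=e_1$. Let $z_1=-\ell_1e$ and $z_2=\ell_2e$. Varying $e$ and using $t_1\ell_1=t_2\ell_2$, we get $D_{x'}v(z_1)=D_{x'}v(z_2)$. Thus there is a polynomial $Q$, equal to $\frac M2s^2$ plus an affine function, such that $v-Q$ and $D_{x'}(v-Q)$ vanish at $z_1$ and at $z_2$.

We now move the point to $x=(s,x')$, move the endpoints to
\[
z_1'=(-\ell_1+h_1,x'),\qquad z_2'=(\ell_2-h_2,x'),
\]
and replace $M$ by $M(1+y)$. If $t_i'$ are the new weights, the new value of $\psi$ is $V-u(x)$, where
\[
V(x,h,y)=Q(x)+\sum_it_i'\,(v-Q)(z_i')-\frac{My}2(\ell_1+s-h_1)(\ell_2-s-h_2).
\]
By maximality, for $(x,h,y)$ near zero,
\begin{equation}\label{max}
u(x)\geqslant V(x,h,y)-\psi\,(1+y)^{-\gamma}\Big(\frac{\eta_0}{\eta(x)}\Big)^{2\gamma},
\end{equation}
with equality at zero. The first derivatives in $h$ and $y$ give
\begin{equation}\label{cri}
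\partial_s(v-Q)(z_i)=0,\qquad M\ell_1\ell_2=2\gamma\psi.
\end{equation}
Let $R$ be the reflection $s\mapsto-s$. Put
\[
X_1=M^{-1}D^2v(z_1),\qquad X_2=M^{-1}R\,D^2v(z_2)R,
\]
and write $X_i=(a_i,b_i,A_i)$, $d_i=1-a_i$, $\vartheta=t_2-t_1$. The function $v-Q$ vanishes at each $z_i$ together with its gradient. Hence, up to an affine function of $x$ and terms of third order in $(x,h,y)$,
\begin{equation}\label{taylor}
\frac2MV=s^2+\sum_it_i\big(A_i[x]+2h_i\,b_i\cdot x-d_ih_i^2+\ell yh_i\big)+\vartheta\ell ys-\ell_1\ell_2y.
\end{equation}
At $x=0$, the second order terms of \eqref{max} together with \eqref{cri} give
\[
\sum_it_i(\ell yh_i-d_ih_i^2)\leqslant\frac{\gamma+1}2\,\ell_1\ell_2y^2\qquad\text{for all }h,y.
\]
This forces $d_i>0$. Choosing $h_i=\ell y/(2d_i)$, we obtain \eqref{hyp}.

\textbf{Step 3. A function touching $u$ from below.} Let $h_1(x)$ and $h_2(x)$ be linear functions, to be chosen. In \eqref{max} we take $1+y=\eta_0^2/\eta(x)^2$, which makes the last term constant. We get $\Phi(x,u(x))\geqslant0$ near $0$, with equality at $0$, where
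\[
\Phi(x,t)=t+\psi-V\Big(x,h(x),\frac{\eta_0^2}{(w(x)-t)^2}-1\Big).
\]
The function $\Phi$ is smooth, and
\[
\partial_t\Phi(0,u(0))=1+\varrho,\qquad0<\varrho:=\frac{M\ell_1\ell_2}{\eta_0}\leqslant\frac{4L^2}{\eta_0M}.
\]
So the equation $\Phi(x,\varphi(x))=0$ defines a smooth function $\varphi$ near $0$ with $\varphi(0)=u(0)$. Since $u$ is continuous and $\partial_t\Phi>0$, we have $\varphi\leqslant u$ near $0$. With $\zeta=w-\varphi$,
\begin{equation}\label{phi}
\varphi(x)=V(x,h(x),y(x))-\psi,\qquad y(x)=\frac{\eta_0^2}{\zeta(x)^2}-1.
\end{equation}

Differentiating \eqref{phi} at $0$ gives $(1+\varrho)D\zeta=Dw-DQ$. Moreover $DQ(0)=\sum t_iDv(z_i)$. Thus the vector
\[
g:=\frac\ell2Dy(0)=-\frac\ell{\eta_0}D\zeta(0)
\]
does not depend on the choice of $h$, and $|g|\leqslant8L^2/(\eta_0M)$. We choose
\[
h_i(x)=\frac{(b_i+g)\cdot x}{d_i}.
\]
At $0$ we have
\[
\frac{\ell_1\ell_2}2D^2y=3t_1t_2\,g^2-\frac{\ell_1\ell_2}{\eta_0}D^2\zeta.
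\]
Hence \eqref{taylor} and \eqref{phi} yield
\[
\frac{D^2\varphi}M=e^2+\sum_it_i\Big(A_i+\frac{(b_i+g)^2}{d_i}\Big)+2\vartheta\,eg-3t_1t_2\,g^2+\frac{\ell_1\ell_2}{\eta_0}D^2\zeta.
\]
Since $\vartheta^2=1-4t_1t_2$ and $\zeta=w-\varphi$, this says that
\begin{equation}\label{hess}
(1+\varrho)D^2\varphi(0)=MH+\varrho D^2w(0),
\end{equation}
where $H$ is the matrix \eqref{H}.

Let $\la_0$ and $\Lambda_0$ be the essential infimum and supremum of $f$ on $B_{2r}(0)$, so that $\la_0\geqslant\theta\Lambda_0$. By Lemma \ref{weak} (1), $X_i\in\Gamma_k$ and $\s_k(X_i)\geqslant\la_0M^{-k}$. If $\eta_0M$ is large, then $|g|\leqslant c$ and Lemma \ref{key} applies. Since $D^2w\in\overline\Gamma_k$, \eqref{hess} shows that $D^2\varphi(0)\in\Gamma_k$. By Lemma \ref{weak} (2),
\[
(1+\varrho)^k\Lambda_0\geqslant M^k\s_k(H)\geqslant\min\Big\{\frac\theta\beta\Lambda_0,\ cM^k\Big\}.
\]
As $\theta>\beta$, this is impossible for large $\eta_0M$. Therefore $P\leqslant C$.

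\textbf{Step 4. Conclusion.} Take $\ell_1=\ell_2=|h|$, where now $h\in\R^n$ and $0<|h|\leqslant r$, and let $\de\to0$. For $x\in G$ and every $M>0$ we obtain
\[
u(x+h)+u(x-h)-2u(x)\leqslant M|h|^2+CM^{-\gamma}\eta(x)^{-2\gamma}.
\]
The choice $M=|h|^{\alpha-1}\eta(x)^{-1-\alpha}$ gives \eqref{pog}.

Let $x$ range over a compact subset of $G$. By \eqref{pog}, the mean of $u-u(x)$ over $\partial B_{2\rho}(x)$ is at most $C\rho^{1+\alpha}$. Since $u$ is subharmonic, Green's formula shows that the nonnegative measure $\Delta u$ satisfies $\Delta u(B_\rho(x))\leqslant C\rho^{n-1+\alpha}$. The Newtonian potential of such a measure is $C^{1,\alpha}$. Hence $u\in C^{1,\alpha}_{\rm loc}(G)$, with bounds that depend in addition only on a positive lower bound for $\eta$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\begin{proof}
After covering, rescaling and multiplying $u$ by a constant, we may assume that $\Omega=B_4$, $\theta\leqslant f\leqslant1$ and $\|u\|_{C^{1,\alpha}(B_4)}\leqslant L$. Put
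\[
p_*=\frac1{1-\theta},\qquad\gamma=\frac{1+\alpha}{1-\alpha}.
\]
Fix $p<p'<\min\{p_*,\gamma\}$ and $0<\ve\leqslant\theta^2$ with $\frac{1-\ve}{1+\ve}\,p_*\geqslant p'$. Let $v=u^\de$. By Lemma \ref{weak},
\[
\s_k(D^2v)\geqslant\theta\ \text{ in }\overline B_3,\qquad\epsilon_\de:=\int_{B_3}\big(\s_k(D^2v)-1\big)^+\to0\ \text{ as }\de\to0.
\]
Fix a unit vector $e$. All lines below are parallel to $e$, and the constants $C$, $M_0$ do not depend on $\de$ or $e$.

\textbf{Step 1. Envelopes along lines.} With the notation \eqref{t}, define for $x\in B_2$
\begin{align*}
v_M(x)&=\sup_{0<\ell_1,\ell_2\leqslant1}\Big(t_1v(x-\ell_1e)+t_2v(x+\ell_2e)-\frac M2\ell_1\ell_2\Big)\geqslant v(x),\\
\cM(x)&=\sup_{0<\ell_1,\ell_2\leqslant1}\frac2{\ell_1\ell_2}\big(t_1v(x-\ell_1e)+t_2v(x+\ell_2e)-v(x)\big),
\end{align*}
and let $U_M=\{v_M>v\}=\{\cM>M\}$. The function $\cM$ is Lipschitz, being a supremum of averages of translates of $v_{ee}$. The function $v_M$ is a supremum of $k$-convex functions with uniformly bounded Hessians. So it is $k$-convex and semi-convex, and it is twice differentiable almost everywhere. Write $S=\s_k(D^2v_M)$. Mollification and Fatou's lemma give $S\,dx\leqslant\mu_k[v_M]$.

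The quotient in the definition of $\cM$ is at most $2L\ell^{\alpha-1}$. Thus only chords of length $\ell\leqslant(2L/M)^{1/(1-\alpha)}$ matter for $v_M$. For $M\geqslant M_0$ these chords satisfy $\ell\leqslant C/M\leqslant\frac14$, and
\begin{equation}\label{gap}
0\leqslant v_M-v\leqslant CM^{-\gamma}.
\end{equation}
It follows that on each line, with coordinate $s$, the function $v_M-\frac M2s^2$ agrees in $B_2$ with the concave envelope of $v-\frac M2s^2$ over the part of the line in $\overline B_3$.

Let $J=(z_1,z_2)$ be a component of the intersection of $U_M$ with a line, and suppose that $J$ meets $B_1$. Then $|J|\leqslant C/M$. On $J$ the function $v_M$ is a parabola with second derivative $M$, which touches $v$ from above at $z_1$ and $z_2$. We put
\[
d_i=1-\frac{v_{ee}(z_i)}M\geqslant0,\qquad d(x)=t_1d_1+t_2d_2\quad\text{for }x=t_1z_1+t_2z_2\in J.
\]

Take $\chi_0\in C_c^\infty(B_1)$ with $0\leqslant\chi_0\leqslant1$ and $\chi_0=1$ on $B_{1/2}$. Let $\chi=\chi_0^N$ for an integer $N\geqslant\gamma$. Since $|J|\leqslant C/M$,
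\begin{equation}\label{chi}
\inf_J\chi\geqslant(1-\ve)\chi(x)-CM^{-\gamma}\qquad\text{for }x\in J.
\end{equation}
We shall derive a differential inequality for the nonincreasing function $E(M)=\int_{U_M}\chi\,dx$.

\textbf{Step 2. An integral bound for $S$.} We use a truncation familiar from pluripotential theory. For $t>0$ the $k$-convex function $\tilde v=\max\{v_M-t,v\}$ equals $v$ in a neighborhood of $B_2\setminus U_M$, and it equals $v_M-t$ on the open set $\{v_M>v+t\}$. Therefore
\[
\int_{\{v_M>v+t\}}\chi S\,dx\leqslant\int_{U_M}\chi\,d\mu_k[\tilde v]
=\int_{U_M}\chi\,d\mu_k[v]+\int\chi\,d\big(\mu_k[\tilde v]-\mu_k[v]\big).
\]
We apply Lemma \ref{mass} and \eqref{gap}, and let $t\to0$. This gives
\begin{equation}\label{up}
\int_{U_M}\chi\,(S-1)\,dx\leqslant CM^{-\gamma}+\epsilon_\de.
\end{equation}

\textbf{Step 3. A pointwise bound for $d$.} Let $x=t_1z_1+t_2z_2\in J$ be a point where $v_M$ is twice differentiable. Translating the chord $J$ in all directions, we see that
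\[
D^2v_M(x)\geqslant X:=t_1D^2v(z_1)+t_2D^2v(z_2).
\]
In particular $S\geqslant\s_k(X)\geqslant\theta$. Moreover $X[e]=M(1-d)$ and $D^2v_M(x)[e]=M$. Let
\[
\Theta(S)=p_*-\theta p_*^2(S-1)
\]
be the tangent line at $S=1$ of the convex function $S/(S-\theta)$. For $S\geqslant\theta$ we have $\Theta(S)\leqslant2p_*$ and $(1-\theta/S)\Theta(S)\leqslant1$. We claim that, if $M_0$ is large,
\begin{equation}\label{point}
d\,\Theta(S)\leqslant1+\ve.
\end{equation}

We may assume that $\Theta(S)>0$, that is, $S<1/\theta$. Then $(n+2)\s_k(X)^{1/k}\leqslant\ve M$, and Lemma \ref{ell} gives
\[
S\geqslant\theta\Big(1+\frac d{(1-d)^++\ve}\Big).
\]
Since $\ve\leqslant\theta^2$, this excludes $d\geqslant1$. For $d<1$ it reads $d\leqslant(1+\ve)(1-\theta/S)$, and \eqref{point} follows.

\textbf{Step 4. The differential inequality.} Fix a line, and let a prime denote differentiation along it. For almost every $M$, the Lipschitz function $\cM$ has a nonzero derivative at every point of the line where $\cM=M$. For such $M$, different components $J$ have no common endpoint.

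Let $J=(z_1,z_2)$. In the definition of $\cM(s)$, keep the left endpoint at $z_1$ and let $\ell_2\to0$. For $s$ near $z_2$ we get
\[
\cM(s)\geqslant\frac{2\big(v(z_1)-v(s)+(s-z_1)v'(s)\big)}{(s-z_1)^2}.
\]
Both sides equal $M$ at $s=z_2$, so their derivatives agree there. This and the symmetric argument at $z_1$ give
\[
|\cM'(z_i)|=\frac{2Md_i}{|J|},\qquad i=1,2.
\]
In particular $d_i>0$. Since $1/d$ is convex on $J$,
\[
M\sum_{\{\cM=M\}}\frac\chi{|\cM'|}\geqslant\sum_J\Big(\inf_J\chi\Big)\frac{|J|}2\Big(\frac1{d_1}+\frac1{d_2}\Big)\geqslant\sum_J\int_J\frac{\inf_J\chi}d\,ds.
\]
By \eqref{point} and \eqref{chi}, wherever $v_M$ is twice differentiable,
\[
(1+\ve)\frac{\inf_J\chi}d\geqslant\Theta(S)^+\inf_J\chi\geqslant(1-\ve)\chi\,\Theta(S)-CM^{-\gamma}.
\]
By the coarea formula on each line and Fubini's theorem, for almost every $M$ the integral of $\sum_{\{\cM=M\}}\chi/|\cM'|$ over all lines is at most $-E'(M)$. Using \eqref{up}, we conclude that for almost every $M\geqslant M_0$,
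\[
-ME'(M)\geqslant\frac{1-\ve}{1+\ve}\int_{U_M}\chi\,\Theta(S)\,dx-CM^{-\gamma}
\geqslant p'E(M)-C(M^{-\gamma}+\epsilon_\de).
\]
The singular part of the derivative of $E$ is nonpositive, and $p'<\gamma$. Integrating the derivative of $M^{p'}E$, we therefore obtain
\begin{equation}\label{decay}
E(M)\leqslant C(M^{-p'}+\epsilon_\de),\qquad M\geqslant M_0.
\end{equation}

\textbf{Step 5. Conclusion.} For $0<h\leqslant1$ let $D_hu(x)=h^{-2}(u(x+he)+u(x-he)-2u(x))$. Then $D_hv\leqslant\cM$. Letting $\de\to0$ in \eqref{decay}, we find
\[
\big|\{x\in B_{1/2}\mid D_hu(x)>M\}\big|\leqslant CM^{-p'},\qquad M\geqslant M_0.
\]
So $(D_hu)^+$ is bounded in $L^p(B_{1/2})$, uniformly in $h$. Hence the distribution $u_{ee}$ is bounded above by a function with controlled $L^p$ norm. We sum over an orthonormal basis and use $\Delta u\geqslant0$ to get $\|\Delta u\|_{L^p(B_{1/2})}\leqslant C$. The Calder\'on--Zygmund estimate gives $\|u\|_{W^{2,p}(B_{1/4})}\leqslant C$.

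The last assertion of the theorem follows by taking $\alpha$ close to $\theta$ in Theorem \ref{thm1}.
\end{proof}

\section{Proof of Corollaries \ref{cor1} and \ref{cor2}}

By Theorems \ref{thm1} and \ref{thm2}, it suffices in each case to find a Lipschitz barrier $w$ such that $w-u\geqslant c>0$ near $\overline{\Omega'}$ and $\{u<w\}$ stays away from the boundary, with controlled constants.

\begin{proof}[Proof of Corollary \ref{cor1}]
(A) Fix once and for all one weak solution $u_0$ in $\Omega$ with zero boundary values and density between $\la$ and $\Lambda$. It is negative in $\Omega$, being subharmonic and nonconstant. With $K=(\Lambda/\la)^{1/k}$, the comparison principle gives $Ku_0\leqslant u\leqslant u_0/K$ for every other such solution $u$. So we may take for $w$ a negative constant close to zero.

(B) By \cite[Theorem 3]{CNS}, there are $v_\la,v_\Lambda\in C^\infty(\overline\Omega)$ with the boundary values of $u$, with Hessians in $\Gamma_k$, and with $\s_k$ equal to $\la$ and $\Lambda$ respectively. By comparison, $v_\Lambda\leqslant u\leqslant v_\la$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ near $\overline{\Omega'}$, and put
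\begin{equation}\label{bar}
w=v_\la+c(2\chi-1).
\end{equation}
For small $c>0$ this function is $k$-convex. We have $w-u\geqslant c$ where $\chi=1$, and $\{u<w\}\subset\operatorname{supp}\chi\cup\{v_\la-v_\Lambda>c\}$.
\end{proof}

\begin{remark}\label{k2}
Let $k=2$. Li and Wu \cite{LW} proved that continuous $2$-convex solutions of $\s_2(D^2v)=1$ are smooth in every dimension. Hence \eqref{bar} is a barrier in any ball compactly contained in $\Omega$, whatever the boundary values of $u$ are. Thus the interior regularity of \cite{He,Ly1} holds with every $\alpha<\la/\Lambda$ and $p<\Lambda/(\Lambda-\la)$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $a_j\geqslant0$, the roots $y_j$ are nonnegative. By Vi\`ete's formulas,
\[
F(X)=\s_k\big(X\oplus\operatorname{diag}(y_1,\dots,y_m)\big),
\]
as observed in \cite{DXZ}. Zero roots can be discarded, so we assume that all $y_j>0$. The function
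\[
U(x,z)=u(x)+\frac12\sum_{j=1}^my_jz_j^2
\]
is $k$-convex in $\Omega\times\R^m$. It solves $\s_k(D^2U)=f(x)$, and this right-hand side satisfies \eqref{pinch}.

Because $m<k$, we have $F(0)=0$. Choose $c_1>0$ with $F(2c_1I)<\la$. By Lemma \ref{sigmak} (1), the inequality $D^2u\leqslant2c_1I$ holds at no point. So neither $u$ nor $u-c_1|x-x_0|^2$ has an interior maximum. It follows that $u\leqslant0$, and then that
\[
u(x_0)\leqslant-c_1\operatorname{dist}(x_0,\partial\Omega)^2,\qquad x_0\in\Omega.
\]
Hence, for small $c>0$, we have $U\leqslant-2c$ in a fixed neighborhood of $\overline{\Omega'}\times\{0\}$. The set $\{U<-c\}$ is bounded, and its distance to $\partial\Omega\times\R^m$ is controlled by the modulus of continuity of $u$. We apply Theorems \ref{thm1} and \ref{thm2} to $U$ with $w=-c$. The exponents do not depend on the dimension, so \eqref{est} follows.
\end{proof}

\end{document}
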